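\documentclass[oneside,english,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\OO{\mathcal{O}}
\newcommand\CC{\mathcal{C}}
\newcommand\m{\mathfrak{m}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sz}{size}
\def\E{{\sf E}}
\def\Pr{{\sf P}}
\def\eps{\varepsilon}

\begin{document}

\title{One can hear the shape of almost every cave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle walks on a finite graph, crossing each edge at rate $1$,
and we are told only when it is at one fixed node. We prove that for
almost every graph, and every choice of the node, this information
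determines the graph up to isomorphism. The same holds for almost
every regular graph, which is therefore determined among regular
graphs by the return times of the simple random walk. The main tool is
a sieve showing that certain polynomials in the edges of a random graph
have no large common prime factor.
\end{abstract}
\maketitle

\section{Introduction}

Benjamini, Kozma, Lov\'asz, Romik and Tardos \cite{BKLRT} left a
spelunker in the dark, with nothing to go on but the sound of a bat
that passes him from time to time. They found caves that he cannot
tell apart, however long he listens. We show that he would have to be
very unlucky to be in such a cave.

Let $G$ be a connected simple graph on a set $V$ of $n$ nodes, with
adjacency matrix $A$, degrees $d_i$ and Laplacian
$L=\mathrm{diag}(d_i)-A$. The bat starts at a root $r$ and crosses each
edge at rate $1$. This is the motion of one particle of the interchange
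process; on a regular graph it is the simple random walk run by a
Poisson clock. We observe only the set of times when the bat is at
$r$. Almost surely, this determines the return probabilities
\[
p_t=e_r\cdot e^{-tL}e_r\qquad(t\ge0).
\]
Two rooted graphs {\it sound alike} if they have the same return
probabilities. We call $G$ {\it audible} if, for every $r$, every finite
connected rooted graph that sounds like $(G,r)$ is isomorphic to
$(G,r)$. Nothing else is assumed about the competing graph, not even its
number of nodes.

\begin{theorem}\label{ALL}
Almost every graph is audible.
\end{theorem}

\begin{theorem}\label{REG}
Almost every regular graph is audible. In particular, for almost every
regular graph $G$ and every root $r$, the return time distribution of
the discrete time simple random walk determines $(G,r)$ among all
connected regular graphs.
\end{theorem}

``Almost every'' refers to labeled graphs on $n\to\infty$ nodes. By
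Cramer's rule, the two theorems also show that almost every graph, and
almost every regular graph, is determined by the spectrum of $L$
together with the spectrum of any one of its principal submatrices of
order $n-1$. We do not settle the case of the discrete time simple
random walk on irregular graphs; see Section \ref{CONCL}.

Both theorems follow from a single statement. Call a degree sequence
{\it admissible} if its sum is even, $|d_i-n/2|\le\sqrt n\ln n$ for all
$i$, and either all the $d_i$ have the same parity (the {\it pure} case)
or each parity occurs at least $n/3$ times (the {\it mixed} case).

\begin{theorem}\label{MAIN}
A uniformly random graph with a given admissible degree sequence is
audible with probability $1-o(1)$, uniformly in the sequence.
\end{theorem}

The question of what returns reveal goes back to \cite{BL}. In
\cite{BKLRT} they are used to recover eigenvalues, and to estimate the
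spectral gap of a node-transitive graph. Whole graphs have been
recovered from richer observations. Bl{\aa}sten, Isozaki, Lassas and Lu
\cite{BILL} watch a set of nodes satisfying a condition on distances.
Nguyen \cite{Ng} shows that if the walker reports a random color at
every node, then all graphs can be recovered exactly when the number of
colors is much larger than $n^{4/3}$. For one observed node, Benjamini,
Helman Tov and Zhukovskii \cite{BHZ} show that the noisy voter model
distinguishes two independent random graphs. We have to distinguish a
random graph from all other graphs at once.

The closest earlier result is the theorem of Xiang \cite{X} that almost
every graph is determined by the adjacency spectra of itself and its
complement. We share its starting point, due to Wang and Xu \cite{WX}: a
competitor gives a rational orthogonal matrix, and each prime in the
denominator gives an isotropic eigenvector over a finite field. We also
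use the language of $\Z[\lambda]$-modules, as in \cite{VW,X}.

The difficulty is that these primes can be enormous. In \cite{X} the
observed vector is the all-ones vector, and Seidel switching makes it
independent of the matrix. The dangerous primes can then be listed
first and excluded afterwards. For a single node of a Laplacian we know
of no such list, since changing the edges at the root changes the rest
of the matrix. What is needed is a sieve like Ekedahl's \cite{Ek}, but
that sieve requires variables with a long range, and ours are bits. In
Section \ref{SIEVE} we build a substitute. We make $K$ random
modifications of the graph, and show that their dangerous primes are
distinct and all lie on one arithmetic curve of size about $K^{1/3}$.
Such a curve turns out to have no room for them. Sections \ref{HARM} and
\ref{SWITCH} supply the probabilistic input, Section \ref{SMALL} treats
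the small primes, and Section \ref{END} completes the proof.

\section{Examples}

\begin{example}
The Shrikhande graph and the $4\times4$ rook's graph are node-transitive
and have the same spectrum, so they sound alike. The regular graphs in
\cite[Example 2]{BKLRT} show that even an expander can sound like a graph
with a cutpoint.
\end{example}

\begin{example}\label{GM}
Let $S$ consist of four pairwise nonadjacent nodes of equal degree,
$r\notin S$, and suppose that every other node has $0$, $2$ or $4$
neighbors in $S$. For each node with two neighbors in $S$, replace them
by the other two (Godsil--McKay switching). This conjugates $L$ by an
orthogonal matrix that fixes $e_r$ and has entries $0,1,\pm\frac12$, so
the new graph sounds like the old one. Matrices with denominator $2$
will be the last ones that we exclude.
\end{example}

\section{Preparation: lattices and counting}

Throughout, $n$ is large, $c$ and $C$ are positive constants, and
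\[
\theta=\lceil e^{\sqrt{\ln n}}\rceil,\qquad \Theta=e^\theta,\qquad
s=\lfloor\sqrt\theta\rfloor .
\]
Thus $\theta=n^{o(1)}$. A quantity is {\it moderate} if it is at most
$\exp((\ln n)^{O(1)})$, {\it negligible} if it is eventually below
$\exp(-(\ln n)^C)$ for every $C$, and {\it tiny} if it is at most
$\exp(-n^c)$. Both $1/\Theta$ and $2^{-s}$ are negligible. Characters
take values in $\R/\Z$.

\subsection{Return probabilities and lattices}

Put $\OO=\Z[\lambda]$. Its maximal ideals are $\m=(p,\varphi)$ with $p$
prime and $\varphi$ irreducible modulo $p$. We call $\m$ {\it small} if
the field $k(\m)=\OO/\m$ has at most $\Theta$ elements, and {\it large}
otherwise. There are at most $N$ maximal ideals of index $N$. Let
$\lambda$ act on $\Z^V$ as $L$, and consider the $\OO$-module
\[
\CC=\Z^V/(\OO e_r+\Z\one).
\]
A {\it witness} for $\m$ is a nonzero $v\in k(\m)^V$ with
\[
Lv=\lambda v,\qquad v_r=0,\qquad \one\cdot v=0 .
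\]
Witnesses are the nonzero homomorphisms $\CC\to k(\m)$, so one exists if
and only if the localization $\CC_\m$ is nonzero. In this case $\m$ is
{\it relevant}. It is {\it isotropic} if it has a witness with
$v\cdot v=0$.

\begin{lemma}\label{LATTICE}
Suppose that $\CC$ is finite and that $(G',r')$, with Laplacian $L'$,
sounds like $(G,r)$. Then there is a rational orthogonal matrix $Q$ with
$QL'=LQ$, $Qe_{r'}=e_r$ and $Q\one=\one$. If $\Lambda$ is the lattice
spanned by its columns, then $B=(\Lambda+\Z^V)/\Z^V$ is a submodule of
$\Hom(\CC,\Q/\Z)$, and $B_\m=0$ unless $\m$ is isotropic.
\end{lemma}

\begin{proof}
As $p_t\to1/n$, the graphs have the same number of nodes. The vector
$\one/n$ is the projection of $e_r$ on $\ker L$, so it lies in the span
of the $L^ke_r$. Since $\CC$ is finite, these span $\Q^V$. The derivatives
of $p_t$ at $0$ give their inner products. Hence
$L'^ke_{r'}\mapsto L^ke_r$ defines the required $Q$. The lattice $\Lambda$
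is $L$-invariant, contains $e_r$ and $\one$, and has integral inner
products. This embeds $B$ in $\Hom(\CC,\Q/\Z)$.

If $B_\m\ne0$, there is $z\in\Lambda\setminus\Z^V$ with
$\m z\subset\Z^V$. Modulo $p$, the vector $y=pz$ is nonzero and is killed
by $\varphi(L)$, and the $L^ky$ are orthogonal to each other, to $e_r$ and
to $\one$. Their span over $k(\m)$ contains an eigenvector with eigenvalue
$\lambda$, which shows that $\m$ is isotropic.
\end{proof}

\subsection{Graphs with given degrees}

From now on $G$ is uniform with an admissible degree sequence. A special
case of the formula of McKay and Wormald \cite{MW} says that if
$d_i=n/2+O(\sqrt n\ln n)$ and $\sum d_i=\mu n(n-1)$ is even, then the number
of graphs with these degrees is
\begin{equation}\label{MWF}
e^{O(\ln^4n)}\bigl(\mu^\mu(1-\mu)^{1-\mu}\bigr)^{\binom n2}
\prod_i\binom{n-1}{d_i}.
\end{equation}
In particular, every event is at most $\exp(O(n\ln^2n))$ times more likely
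for $G$ than for $G(n,1/2)$. Now delete a node with a prescribed
neighborhood. The middle factor of (\ref{MWF}) grows by
$2^ne^{O(\ln^2n)}$, a binomial coefficient of this size disappears, and each
of the others is multiplied by $\frac12+O(\ln n/\sqrt n)$. Repeating this,
we get for every set $S$ of $O(n^{1/3})$ nodes
\begin{equation}\label{LOCAL}
\Pr(\text{the edges meeting $S$ are prescribed ones})\le
2^{-|S|n}e^{O(|S|\sqrt n\ln n)}.
\end{equation}

The {\it zero pattern} of a list of polynomials at a point records which
of them vanish there. The next lemma is a form of a result of Nelson
\cite{Ne}.

\begin{lemma}\label{PATTERN}
Take $M$ integer polynomials in $N$ variables, of degree at most $D$ and
with coefficients of $\ell^1$-norm at most $e^D$. They have at most
$(2MD)^{O(N)}$ zero patterns over all fields together.
\end{lemma}

\begin{proof}
For each of the $k$ patterns, multiply the polynomials that do not vanish.
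These products have distinct subset sums. Indeed, given a relation with
coefficients $\pm1$, evaluate it at a point realizing the pattern of a term
with fewest factors; only that term survives. Hence
$2^k\le(3ke^{MD})^{(MD+1)^N}$, which gives the bound.
\end{proof}

We often use that a symmetric matrix of rank $k$ has a nonsingular
principal submatrix of order $k$.

\begin{lemma}\label{BASIC}
Except with tiny probability, the following hold.

{\rm(a)} For every field $F$ and $\lambda\in F$, every principal submatrix
of $L-\lambda$ has corank at most $n^{0.55}$.

{\rm(b)} For disjoint $U,U'\subset V$ and primes $p\le\Theta$, the rank of
$A_{U,U'}$ modulo $p$ is at least $\min(|U|,|U'|)-n^{0.55}$.

{\rm(c)} Let $|S|\le4$, and let $U$ be the set of nodes whose degree has a
given parity. Each subset of $S$ is the neighborhood in $S$ of
$2^{-|S|}|U|+O(n^{0.85})$ nodes of $U$.

{\rm(d)} There are no $n/60$ disjoint $4$-sets with an even number of edges
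between any two of them.
\end{lemma}

\begin{proof}
Part (c) follows from (\ref{LOCAL}) and Chernoff's bound. For the rest it
suffices to get failure probability $\exp(-cn^{1.1})$ in $G(n,1/2)$. For (d)
this is a union bound. Put $m=\lceil n^{0.55}\rceil$. If (b) fails, some
$m\times m$ block is determined by $p$ and by the rows and columns through a
maximal nonsingular submatrix. This has probability at most
$\Theta C^n2^{-m^2}$.

If (a) fails, there are disjoint $U,W$ with $|W|=m$ such that
$L_{ij}=L_{i,U}(L-\lambda)_{U,U}^{-1}L_{U,j}$ for all distinct $i,j\in W$.
Given the edges not inside $W$, the graph on $W$ is then determined by a zero
pattern of polynomials in $\lambda$. By Lemma \ref{PATTERN} the probability
is at most $C^n n^{O(1)}2^{-\binom m2}$.
\end{proof}

Note that (c) implies that $G$ is connected.

\section{Almost harmonic functions}\label{HARM}

Fix a node $w\ne r$. Put $V_0=V\setminus\{r,w\}$, and let $T$ be the
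principal submatrix of $L-\lambda$ on $V_0$. The {\it type} of $i\in V_0$ is
$(A_{ir},A_{iw},d_i\bmod 2)$. Let $I^+$ be the set of nodes of $V_0$ adjacent
to $r$ but not to $w$, let $I^-$ be the set of those adjacent to $w$ but not
to $r$, and let $I=I^+\cup I^-$. By Lemma \ref{BASIC}(c),
$|I^\pm|=n/4+O(n^{0.85})$. We record that
\begin{equation}\label{CONST}
(T\one)_i=A_{ir}+A_{iw}-\lambda .
\end{equation}

A function $v$ from $V_0$ to an $\OO$-module $H$ is {\it almost harmonic} if
there are $c_\tau\in H$ such that $(Tv)_i=c_\tau$ whenever $i$ has type
$\tau$, with at most $n^{0.6}$ exceptional nodes $i$. We show that such
functions have no additive structure on $I$. The method belongs to inverse
Littlewood--Offord theory; compare the containers of \cite{CMMM}.

\subsection{Anchors}

Condition on the edges at $r$ and $w$, assuming Lemma \ref{BASIC}(c) for
$S=\{r,w\}$. The graph $G_0$ on $V_0$ is uniform with given degrees, and
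(\ref{LOCAL}) applies to it.

Let $J$ be a family of at most $n^{1/3}$ disjoint pairs of nodes of $V_0$,
whose members we call {\it anchors}. A pair is {\it active} at a non-anchor
$i$ if exactly one of its members is adjacent to $i$. The choice of this
member is a {\it coin at $i$}. Let $\tilde G$ be obtained from $G_0$ by
tossing all coins afresh. Given everything but the coins, $G_0$ is $\tilde G$
conditioned on the degrees of the anchors. For each pair, this prescribes a
feasible value $b=O(\sqrt n\ln n)$ for heads minus tails, which has
probability at least $e^{-|b|}/(n+1)$. So every event is at most $e^{o(n)}$
times more likely for $G_0$ than for $\tilde G$. Once $J$ is fixed, we
therefore compute in $\tilde G$, keeping the diagonal of $T$ unchanged.

Give the anchors values $v_j$ in an abelian group. Let $P$ be the law of
$\sum_{jj'\in J}\eta_{jj'}(v_j-v_{j'})$, where the $\eta$'s are independent,
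equal to $\pm1$ with probability $1/16$ each and to $0$ otherwise. Its
Fourier transform
\[
\hat P(\chi)=\prod_{jj'\in J}
\Bigl(1-\tfrac18\bigl(1-\cos2\pi\chi(v_j-v_{j'})\bigr)\Bigr)
\]
is positive, so $\rho=P(0)=\int\hat P\,d\chi$ is its largest atom.

Let $\rho_i$ be the largest atom of $\sum_{j\text{ anchor}}A_{ij}v_j$ as the
coins at $i$ vary. It is at most
$\int\prod|\cos\pi\chi(v_j-v_{j'})|\,d\chi$, the product being over the pairs
active at $i$. Since $\frac12(1+|\cos\alpha|)\le1-\frac18(1-\cos2\alpha)$, the
average of $\rho_i$ over all sets of active pairs is at most $\rho$. By
(\ref{LOCAL}), the joint law of the sets of active pairs is at most $e^{o(n)}$
times the uniform law. Hence for every set $U$ of non-anchors,
\begin{equation}\label{ROWS}
\E\prod_{i\in U}\rho_i\le e^{o(n)}\rho^{|U|}.
\end{equation}
This bounds the probability that $Av$ takes prescribed values on $U$, for a
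given $v$.

Now fix a small $\delta>0$ and put $D_\delta=\{a:P(a)\ge(1-\delta)\rho\}$. We
have
\[
\rho-P(a)=\int(1-\cos2\pi\chi(a))\hat P(\chi)\,d\chi .
\]
The square root of this is subadditive in $a$, so
$D_\delta+D_\delta\subset D_{4\delta}$. Moreover, adding to $J$ a pair whose
difference is outside $D_\delta$ multiplies $\rho$ by at most $1-\delta/8$.
Given a function $v$ on a set of nodes, we choose anchors {\it greedily},
adding such pairs for as long as possible. In the end
\begin{equation}\label{GREEDY}
\rho\le(1-\delta/8)^{|J|},
\end{equation}
and the values at the non-anchors lie in $a+D_\delta$, where $a$ is any one of
them. Furthermore,
\begin{equation}\label{DICH}
\rho|D_\delta|\le0.9\quad\text{or}\quad
H_1=D_\delta+D_\delta\text{ is a group with }\rho|H_1|\le(1-4\delta)^{-1}.
\end{equation}
This is Freiman's argument. If the first alternative fails, then
$|H_1|<\frac32|D_\delta|$. As $D_\delta$ is symmetric, $D_\delta+x$ then covers
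more than half of $D_\delta$ for every $x\in H_1$. Any two such translates
meet, so $H_1$ is closed under subtraction.

\subsection{Values in finite modules}

An {\it $s$-span} is a set $\{\sum_{k\le s}m_kt_k:m_k\in\{0,\pm1\}\}$. A {\it
test set} in a finite abelian group is an $s$-span, the preimage of an arc
under a character, or a union of at most $20$ cosets of subgroups.

\begin{prop}\label{FINITE}
There is $\eps>0$ such that the following holds except with tiny probability.
Let $H$ be an $\OO$-module with $\ln|H|\le n^{0.3}$, let $v:V_0\to H$ be almost
harmonic, and let $H_0$ be the group generated by the differences $v_i-v_j$.
Then $H_0$ is a submodule. If a test set $Y$ covers at most a fraction
$1-2^{-20}$ of the coset of $H_0$ containing the values of $v$, then
$v_i\notin Y$ for at least $\eps n$ nodes $i\in I$.
\end{prop}

\begin{proof}
Choose anchors greedily in $V_0$. Since $\rho\ge1/|H|$, (\ref{GREEDY}) gives
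$|J|=O(n^{0.3})$. There are $e^{o(n)}$ ways to choose the module $H$, the
anchors, the exceptional nodes, the values at these nodes, the elements $a$ and
$c_\tau$, and a bounded number of test sets. We fix these data and let $U$ be
the set of remaining nodes.

If $\rho|D_\delta|\le0.9$, there are at most $(0.9/\rho)^{|U|}$ choices for $v$.
By (\ref{ROWS}) this case has exponentially small probability. So assume that
$H_1$ is a group.

Suppose that some anchor $j$ has $v_j\notin a+H_1$. Replace its pair by $ji$,
where $i$ is a non-anchor, and let $\rho'$ be the new value of $\rho$. On
$H_1^\perp$, which has measure $1/|H_1|$, the new factor of $\hat P$ has mean
$7/8$. The integral of the old $\hat P$ over $H_1^\perp$ is
$P(H_1)/|H_1|\ge(1-4\delta)\rho$, so its integral elsewhere is at most
$4\delta\rho$. The removed factor was at least $3/4$. Hence
\[
\rho'|H_1|\le\frac78+\frac43\cdot\frac{4\delta}{1-4\delta}<0.9,
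\]
and the same count, with the new anchors, excludes this case.

So all values lie in $a+H_1$. Take for each type $\tau$ a test set $Y_\tau$
covering at most a fraction $1-2^{-20}$ of this coset. Suppose that all but
$\eps n$ nodes of $I$ have their value in the set for their type. By
(\ref{ROWS}) and (\ref{DICH}), such a $v$ exists with probability at most
\[
e^{o(n)}\binom n{\lfloor\eps n\rfloor}(1-2^{-20})^{n/3}(1-4\delta)^{-n},
\]
which is exponentially small if $\delta$ and $\eps$ are small. We exclude this
too. Taking a coset of $H_0$ as the test set shows that $H_0=H_1$, and the
second assertion follows.

Finally, by (\ref{CONST}) the equation at a node of type $\tau$ gives
$(A_{ir}+A_{iw}-\lambda)v_i\in c_\tau+H_0$. This confines $v_i$ to a coset of
$\{h\in H_0:\lambda h\in H_0\}$ depending only on $\tau$. By the above, this
subgroup is all of $H_0$.
\end{proof}

We will use the following consequence. If $v$ is as in Proposition
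\ref{FINITE} and $\chi$ is a character for which $\chi(v)$ is not constant, then
\begin{equation}\label{SPREAD}
\sum_{j\in I^+,\,k\in I^-}\bigl(1-\cos2\pi\chi(v_j-v_k)\bigr)\ge cn^2 .
\end{equation}
Otherwise, by averaging, one arc of length $1/10$ would contain $\chi(v_i)$ for
all but $O(cn)$ nodes of $I$. But such an arc covers at most half of a coset of
a nontrivial finite subgroup of $\R/\Z$.

\subsection{Values in large fields}

A field $F$ with a chosen element $\lambda$ is {\it large} if the subring
generated by $\lambda$ has more than $\Theta$ elements.

\begin{prop}\label{FIELD}
Except with tiny probability, the following holds for all large fields $F$. If
$v:V_0\to F$ is almost harmonic and not constant, and $Y$ is an $s$-span, then
$v_i\notin Y$ for more than $n^{0.9}$ nodes $i\in I$.
\end{prop}

\begin{proof}
Suppose not, and let $t_1,\dots,t_s$ generate $Y$. Let $E$ consist of the
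exceptional nodes and the nodes $i\in I$ with $v_i\notin Y$. We will enlarge
$E$, keeping $|E|=O(n^{0.9})$, so there are $e^{o(n)}$ choices for it.

{\it Case 1: the characteristic is $0$ or exceeds $\Theta$.} Choose anchors
greedily in $I\setminus E$. The law $P$ has at most $(4|J|+1)^s$ atoms, so
(\ref{GREEDY}) shows that $|J|$ and $\ln(1/\rho)$ are $O(s\ln s)=o(\theta)$.
Nonzero subgroups of $F$ have more than $\Theta$ elements. So by (\ref{DICH}),
either $\rho|D_\delta|\le0.9$ or $v$ is constant on the non-anchors of
$I\setminus E$. In the second event, move the anchors to $E$ and use instead a
single pair $jj'$ in $V_0$ with $v_j\ne v_{j'}$; then $\rho=7/8$. In both events,
add the anchors to $E$ and put $U=I\setminus E$. By Lemma \ref{BASIC}(a) we can
add a few more nodes to $E$ so that $T$ is nonsingular on
$U'=V_0\setminus(I\cup E)$.

A {\it label} of an element of $Y$ is a coefficient vector that represents it.
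Record $E$, $J$, a label of $a$, labels of the greedy anchors, and the zero
pattern of the forms $\sum m_kt_k$ with integer $|m_k|\le\theta$. By Lemma
\ref{PATTERN} there are $e^{o(n)}$ records. The record determines $\rho$, each
$\rho_i$ as a function of the active pairs, and a list of at most $0.9/\rho$
labels covering all the values on $U$. Assign such a label to each node of $U$.

Now condition on everything but the coins at $U$. Regard $\lambda$, the $t_k$,
the $c_\tau$ and the values on $E$ as $O(n^{0.9})$ variables. The equations at
$U'$ express $v$ on $U'$ in these variables, by Cramer's rule. For each $i\in U$
and each outcome of the coins at $i$, the equation at $i$ then says that a
certain integer polynomial vanishes. Lemma \ref{PATTERN}, with $M\le n2^{|J|}$ and
$D=n^3$, shows that these polynomials have $e^{o(n)}$ zero patterns. Take a
pattern realized at a point that agrees with the record and makes $T$
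nonsingular on $U'$ (and has $v_j\ne v_{j'}$, in the second event). The probability
that the coins select a vanishing polynomial at every $i\in U$ is at most
$\prod\rho_i$. By (\ref{ROWS}), the total probability is at most
$e^{o(n)}0.9^{|U|}$.

{\it Case 2: the characteristic is a prime $p\le\Theta$.} Let $H_1$ be the
$\F_p$-span of all $t_k,\lambda t_k,\lambda^2t_k,c_\tau,\lambda c_\tau$. Suppose
first that $v$ has a value outside $H_1$. Choose an $\F_p$-linear map
$\chi:F\to\F_p$ killing $H_1$ with $u=\chi(v)\ne0$, and put $u'=\chi(\lambda v)$.
Take one pair of anchors with $u_j\ne u_{j'}$, add it to $E$, and let
$U=V_0\setminus(I\cup E)$. The equations for $v$ show that both $u$ and $u'$ lie in
the space
\[
\{z\in\F_p^{V_0}:\ z_i=(Az)_i=0\text{ for }i\in I\setminus E\}.
\]
This space does not depend on the coins at $U$, and by Lemma \ref{BASIC}(b) we may
assume that its dimension is $O(n^{0.9})$. So there are $e^{o(n)}$ choices for
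$(p,u,u')$. On $U$ we have $(Au)_i=d_iu_i-u_i'$. By (\ref{ROWS}) this has
probability at most $e^{o(n)}(7/8)^{|U|}$.

So $v$ takes its values in $H_1$. Extend multiplication by $\lambda$ from $H_1$ to
any endomorphism of $H=H_1+\lambda H_1$, and apply Proposition \ref{FINITE}. The
group $H_0\subset H_1$ is nonzero and closed under multiplication by $\lambda$, so
$|H_0|>\Theta>2|Y|$. Hence $Y$ misses $v_i$ for $\eps n$ nodes of $I$, a
contradiction.
\end{proof}

Call $G$ {\it good} if the conclusions of Lemma \ref{BASIC} and Propositions
\ref{FINITE} and \ref{FIELD} hold for all pairs $r,w$. This fails with tiny
probability.

\section{Switching at the root}\label{SWITCH}

\subsection{Random moves}

For $j\in I^+$ and $k\in I^-$, we can replace the edges $rj,wk$ by $rk,wj$. This
preserves the degrees and the matrix $T$, and adds $e_j-e_k$ to the vector
$a=(A_{iw})_{i\in V_0}$. A similar reshuffling of neighbors is used for Laplacians
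in \cite{NW}.

A {\it random move of rate $\nu$} is a sum $x$ of a Poisson$(\nu)$ number of
independent uniform vectors $e_j-e_k$ of this kind. It can be split into
independent moves of smaller rates. All our rates will satisfy
$\sqrt n/(\ln n)^{O(1)}\le\nu\le\sqrt n$. A move is {\it proper} if all its nodes
$j,k$ are distinct, and then it defines a graph $G_x$.

For good $G$, a move of rate $\sqrt n$ is proper with probability at least $c$.
The probability of passing from $G$ to $G_x$ equals that of passing back, since
$|I^\pm|$ do not change. Therefore every set $\mathcal A$ of graphs satisfies
\begin{equation}\label{TRANSFER}
\Pr(G\in\mathcal A)\le C\max_{G\text{ good}}
\Pr_x(x\text{ is proper},\ G_x\in\mathcal A)+\text{tiny}.
\end{equation}
In estimates about random moves, a good graph $G$ is fixed.

Let $Z\subset V_0$ have at most $n^{0.55}$ nodes. Let $g\in\OO$ be the determinant
of $T$ on $V_0\setminus Z$, and let $\Gamma$ be the inverse of this submatrix,
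padded with zeros. For $u\in Z$ put $y_u=e_u-\Gamma Te_u$; then $Ty_u$ is supported
on $Z$. For $a\in\Z^{V_0}$ define
\[
q(a)=d_w-\lambda-a\cdot\Gamma a,\qquad
\ell_r(a)=1+a\cdot\Gamma\one,\qquad
\ell_u(a)=-a\cdot y_u\quad(u\in Z).
\]
These lie in $\OO[1/g]$. If $a$ is the adjacency vector of $w$ and
$y=e_w+\Gamma a$, then $(L-\lambda)y$ vanishes on $V_0\setminus Z$, equals $q$ at
$w$ and equals $\ell_u$ at $u\in Z$, while $\one\cdot y=\ell_r$. Primes on
elements of $\OO[1/g]$ will denote derivatives in $\lambda$.

\begin{lemma}\label{VANISH}
Let $V_0\setminus Z$ index a maximal nonsingular principal submatrix of $T$ over
$k(\m)$, of order equal to the rank. Suppose that $v\in k(\m)^V$ has $v_r=0$,
$v_w=1$, and $Lv=\lambda v$ outside $r$. Then $q(a)$ and all $\ell_u(a)$, $u\in Z$,
vanish modulo $\m$. If $Z=\emptyset$, then also $\one\cdot v=\ell_r(a)$ and
$v\cdot v=-q'(a)$.
\end{lemma}

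\begin{proof}
On $V_0$ we have $Tv=a$ and $a\cdot v=d_w-\lambda$. So $a$ is orthogonal to
$\ker T$, which is spanned by the $y_u$. This gives $\ell_u=0$, hence
$T\Gamma a=a$, hence $a\cdot\Gamma a=a\cdot v$. If $Z=\emptyset$, then
$v=e_w+\Gamma a$ and $\Gamma'=\Gamma^2$.
\end{proof}

The prime $2$ needs care in the pure case. The value $q$ is the quadratic form of
$L-\lambda$ at $y$, with $a$ as the adjacency vector of $w$. Modulo $2$ it is
therefore $\sum(d_i-\lambda)y_i^2\equiv(d_w-\lambda)\ell_r^2$. So in the pure case
\[
\tilde q=\tfrac12\bigl(q-(d_w-\lambda)\ell_r^2\bigr)
\]
also takes values in $\OO[1/g]$. The mixed terms in the expansions of $q(a+b)$ and
$\tilde q(a+b)$ are, respectively,
\begin{equation}\label{POLAR}
-2a\cdot\Gamma b\qquad\text{and}\qquad
-a\cdot\Gamma b-(d_w-\lambda)(a\cdot\Gamma\one)(b\cdot\Gamma\one).
\end{equation}

Call integer vectors $b_1,\dots,b_m$ {\it free} if their supports have total size
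$O(n^{0.55})$ and their restrictions to $V_0\setminus Z$ are linearly independent
over every field. A free family stays free when we add $(\ln n)^{O(1)}$
independent random moves, or differences of two such, except with probability
$\exp(-n^{0.45})$. Indeed, by Chernoff's bound each new vector has an entry $\pm1$
outside $Z$ and outside all the other supports.

\begin{lemma}\label{NONCONST}
If the $b_k$ are free, then every nontrivial combination
\[
f=c_0\Gamma\one+\sum_{u\in Z}c_uy_u+\sum_kc_k\Gamma b_k
\]
with coefficients in an $\OO[1/g]$-module is almost harmonic and not constant.
\end{lemma}

\begin{proof}
Outside $Z$ we have $Tf=c_0\one+\sum c_kb_k$. If $f$ is constant, compare nodes with
$A_{ir}+A_{iw}=0$ and $1$ in (\ref{CONST}) to get $f=0$. Then $c_0=0$, all $c_k=0$,
and $c_u=f_u=0$.
\end{proof}

\subsection{Equidistribution and anticoncentration}

In what follows $q,\tilde q,\ell_r,\ell_u$ are evaluated at $a_0+x$, where $x$ is a
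random move and $a_0$ is a fixed integer vector with $\|a_0\|_1\le n^2$.

\begin{lemma}\label{FOURIER}
Let $R$ be a quotient of $\OO$ in which $g$ is a unit, with $\ln|R|\le n^{0.3}$.
Let the $b_k$ be free, and consider the vector
$\xi=(q,\ell_r,(\ell_u)_u,(x\cdot\Gamma b_k)_k)$ over $R$. Let $\chi$ be a character,
with first component $\chi_q$. Then $|\E e^{2\pi i\chi(\xi)}|\le\exp(-n^{0.4})$ in
each of the following cases:

{\rm(i)} $\chi_q=0$ and $\chi\ne0$;

{\rm(ii)} $2\chi_q\ne0$;

{\rm(iii)} $R$ is a field of characteristic $2$ and $\chi\ne0$, where in the pure
case $q$ is replaced by $\tilde q$.

Cases {\rm(i)} and {\rm(ii)} also hold when $R$ is a product of at most $20$ fields
$k(\m)$, with distinct $\m$ and a separate set $Z$ for each factor.
\end{lemma}

\begin{proof}
(i) Put $H=\Hom(R,\R/\Z)$. Up to a constant, $\chi(\xi)=(x\cdot f)(1)$, where
$f:V_0\to H$ is as in Lemma \ref{NONCONST}. (For a product, apply that lemma in each
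factor.) By Proposition \ref{FINITE} the differences of $f$ generate a nonzero
submodule, and evaluation at $1$ cannot vanish on such a submodule. Now
(\ref{SPREAD}) and the formula for the characteristic function of a Poisson sum
give the bound $e^{-c\nu}$.

(ii) We decouple, as in \cite{CTV}. Let $x_0,x_1,x_2$ be independent moves of rate
$\nu/2$. By Cauchy--Schwarz, the square of our quantity is at most
\[
\E_{x_1,x_2}\bigl|\E_{x_0}e^{2\pi i\chi(\xi(x_0+x_1)-\xi(x_0+x_2))}\bigr|.
\]
By (\ref{POLAR}) the phase is $-2\chi_q(x_0\cdot\Gamma(x_1-x_2))$ plus a term not
depending on $x_0$. Apply (i) with $b_1=x_1-x_2$.

(iii) We may assume $\chi_q\ne0$. In the pure case argue as in (ii), using the
second expression in (\ref{POLAR}). In the mixed case write
$\chi_q(z)=\frac12\mathrm{Tr}(\gamma^2z)$, and let $d$ be the vector of degrees. In
characteristic $2$,
\[
a\cdot\Gamma a=\Gamma a\cdot T\Gamma a
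=\bigl(a\cdot\Gamma(d+\sqrt\lambda\,\one)\bigr)^2 .
\]
As $\mathrm{Tr}(z^2)=\mathrm{Tr}(z)$, the phase is linear again, and $f$ acquires a
nonzero multiple of $\Gamma d$. Lemma \ref{NONCONST} remains true with this extra
term. Indeed, $d_i\bmod2$ is part of the type. If $f$ is constant, comparing types
of equal parity gives $f=0$, and comparing the two parities then kills the
coefficient of $\Gamma d$. So the proof of (i) applies.
\end{proof}

When $\ln|R|$ and the number of coordinates considered are $n^{o(1)}$, Fourier
inversion turns these bounds into tiny bounds on total variation distance.

\begin{lemma}\label{ATOM}
If $F$ is a large field and $f:V_0\to F$ is almost harmonic and not constant, then
all atoms of $x\cdot f$ are at most $2^{3-s}$, which is negligible.
\end{lemma}

\begin{proof}
For every $(s-2)$-span $Y$, a uniform pair $(j,k)\in I^+\times I^-$ has
$f_j-f_k\notin Y$ with probability at least $cn^{-0.1}$. Otherwise, by averaging, two
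translates of $Y$ would contain the values at all but $n^{0.9}$ nodes of $I$,
contrary to Proposition \ref{FIELD}. Generate $x$ by keeping each term of a move of
rate $2\nu$ with probability $1/2$. Except with tiny probability, the larger move has
$s-2$ terms whose values $f_j-f_k$ each lie outside the span of the previous ones.
These values have distinct subset sums.
\end{proof}

\subsection{A zero estimate}

Let $h$ be a prime element of $\OO$ not dividing $g$, and let $\ell$ be $\ell_r$ or
one of the $\ell_u$. Put $q^*=q$, with one exception: if $h=2$ and we are in the pure
case, put $q^*=\tilde q$ and require $\ell=\ell_r$. For a free family of
$(\ln n)^{O(1)}$ vectors $b_k$, consider the vector over $\OO$
\[
\xi=\bigl(g\ell,\ g^2q^*,\ (g\,x\cdot\Gamma b_k)_k\bigr).
\]

\begin{lemma}\label{ZERO}
Let $\Phi$ be a polynomial over $\OO$ of moderate degree, counting $\lambda$ as a
variable.

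{\rm(a)} If $h\nmid\Phi$, then the probability that $h\mid\Phi(\xi)$ is negligible.

{\rm(b)} If $q^*=q$ and $\Phi\ne0$, then the probability that $\Phi(\xi,\xi')=0$ is
negligible.
\end{lemma}

\begin{proof}
First let $h=p\le\Theta$. Choose $\varphi$ irreducible modulo $p$, with
$\Theta<p^{\deg\varphi}\le\Theta^2$, such that $g$ and $\Phi$ are nonzero modulo
$(p,\varphi)$. This is possible since there are $\Theta^{1-o(1)}$ candidates and only
moderately many are excluded. By Lemma \ref{FOURIER}, $\xi$ is nearly uniform modulo
$(p,\varphi)$, and the Schwartz--Zippel lemma gives (a). For (b), divide $\Phi$ by a
power of $3$ and argue in the same way with $R=\OO/(3,\varphi^2)$. Here we use that
$f\mapsto(f,f')$ is a bijection from $R$ to $(\OO/(3,\varphi))^2$.

For the remaining $h$, let $F$ be an algebraically closed field containing
$\OO/(h)$. It is large, and its characteristic is $0$ or exceeds $\Theta$.

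Suppose first that $\Phi$ modulo $h$ does not involve the quadratic coordinate. Up
to a shift, the other coordinates form an additive function $\zeta(x)\in F^m$. By
Lemmas \ref{NONCONST} and \ref{ATOM}, it lies in a given affine hyperplane with
probability at most $\beta=2^{3-s}$. We intersect translates, as in the zero
estimates of \cite{MWu}. Split $x$ into $m$ independent pieces of equal rate. For
$e<m$, let $\pi_e(D)$ be the supremum of the probability that $\zeta$ of a sum of
$e+1$ pieces lies in $X$, over algebraic sets $X$ of dimension at most $e$ defined by
equations of degree at most $D$. We claim that for moderate $D$ and $t$,
\begin{equation}\label{RECUR}
\pi_e(D)\le\frac1t+t^2D^{2m}\beta+\pi_{e-1}(t^2D),\qquad\pi_{-1}=0.
\end{equation}

By B\'ezout's inequality, $X$ has at most $D^m$ components, each defined by equations
of degree at most $D^m<\Theta$. If a component is invariant under translation by $b$,
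then each line in direction $b$ that meets it does so in more than $\Theta$ points,
and so lies in it. Thus the translations preserving a component form a proper linear
subspace. Take $t$ independent copies $\zeta_1,\dots,\zeta_t$ of the contribution of
the last piece, and put
\[
X'=\bigcup_{i<j}(X-\zeta_i)\cap(X-\zeta_j).
\]
This set is defined by equations of degree at most $t^2D$. Its dimension is below $e$
unless some $\zeta_i-\zeta_j$ carries a component of $X$ onto a component, which has
probability at most $t^2D^{2m}\beta$. A point outside $X'$ lies in at most one of the
$t$ translates. Averaging over them proves (\ref{RECUR}). Iterating it $m$ times keeps
all degrees moderate. As $t$ is an arbitrary moderate number, $\pi_{m-1}(D)$ is
negligible.

In general, the square of our probability is at most the probability that $\Phi$
vanishes at both $x_0+x_1$ and $x_0+x_2$, for independent moves of half the rate. Fix
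$x_1,x_2$, with $x_1-x_2$ and the $b_k$ free. At the two points the linear coordinates
differ by constants, and the quadratic ones differ by
$\tau=\text{const}+2g^2x_0\cdot\Gamma(x_1-x_2)$. So the resultant
\[
\mathrm{Res}_z\bigl(\Phi(\zeta+\alpha_1,z),\,\Phi(\zeta+\alpha_2,z+\tau)\bigr)
\]
vanishes at $\zeta=\zeta(x_0)$, where $\alpha_1,\alpha_2$ are constant vectors. It is a
nonzero polynomial in $(\zeta,\tau)$, since for generic $\zeta$ only finitely many
$\tau$ are differences of roots. Its degree is moderate, so the linear case applies.
\end{proof}

\section{Sieving out the large ideals}\label{SIEVE}

For nonzero $f\in\OO$ put $\sz f=\deg f+\ln M(f)$, where $M$ is the Mahler measure.
Size is additive on products, and is at least $\ln2$ on prime elements. Recall that
$M(f)\le\|f\|_1\le2^{\deg f}M(f)$.

\begin{lemma}\label{BEZOUT}
If $h$ is a prime element not dividing $f$, then at most $2\sz h\,\sz f$ maximal
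ideals contain both.
\end{lemma}

\begin{proof}
This is clear for constant $h$. Otherwise, if $k$ such ideals contain $p$, then the
Sylvester matrix has corank at least $k$ modulo $p$, so $p^k$ divides the resultant.
And $\ln|\mathrm{Res}(h,f)|\le\sz h\,\sz f$.
\end{proof}

\subsection{A curve through many primes}

Let $m$ be a fixed power of $\ln n$, rounded up, and let $K=2^m$. Take independent
moves $x_0$ and $b_k^0,b_k^1$ ($1\le k\le m$) of rate $\nu/(m+1)$, and put
\[
x_\omega=x_0+\sum_kb_k^{\omega_k}\qquad(\omega\in\{0,1\}^m).
\]
Each $x_\omega$ is a move of rate $\nu$. A subscript $\omega$ means evaluation at
$a_0+x_\omega$.

\begin{lemma}\label{CURVE}
Except with negligible probability, the following hold.

{\rm(a)} Given $h$ as above, there is $\Delta\in\OO$ with $h\nmid\Delta$ and
$\sz\Delta\le n^3K^{1/2}$, which lies in the ideal $(g\ell_\omega,g^2q^*_\omega)$ for
every $\omega$.

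{\rm(b)} There is a nonzero $\Delta\in\OO$ with $\sz\Delta\le n^3K^{1/3}$, which lies
in $(g\ell_\omega,g^2q_\omega,(g^2q_\omega)')$ for every $\omega$. If we only require
this for the $\omega$ with $\omega_k=i$, then $\Delta$ can be chosen without looking at
$b_k^{1-i}$.
\end{lemma}

\begin{proof}
Fix the vectors $b_k^i$ that are needed; we may assume that they are free and that
all moves have at most $n$ terms. Let $j=2$ in (a) and $j=3$ in (b). Let $\alpha$ be
the list of the $j$ generators, evaluated at $a_0+x_0$. Let $u$ be the list of the
$g\,x_0\cdot\Gamma b_k^i$, together with their derivatives in (b); it has $m'\le4m$
entries. By (\ref{POLAR}), the ideal belonging to $\omega$ is generated by the entries
of
\[
\alpha-P_\omega(u),
\]
where $P_\omega$ is an affine map over $\OO$ that does not depend on $x_0$. (For
$\tilde q$, first subtract a multiple of the first generator from the second.) Its
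entries have degree at most $3n$ in $\lambda$ and $\ell^1$-norm at most $e^{n^2}$.

Put $D=\lceil(m'+j)(4K)^{1/j}\rceil$. We look for $\Phi(\alpha,u)$, of degree at most
$D$ in $(\alpha,u)$ and at most $3nD$ in $\lambda$, such that $\Phi(P_\omega(u),u)$ is the
zero polynomial for every $\omega$. These are at most $K(6nD+1)\binom{D+m'}{m'}$ linear
equations, with integer coefficients bounded by $e^{n^2D}$. The number of unknowns is
\[
N=(3nD+1)\binom{D+m'+j}{m'+j}\ge(3nD+1)\Bigl(\frac D{m'+j}\Bigr)^j\binom{D+m'}{m'},
\]
at least twice the number of equations. By Siegel's lemma there is a nonzero integer
solution with entries at most $Ne^{n^2D}$. In (a) we divide it by the highest possible
power of $h$, which multiplies its norm by at most $2^{3nD}$.

Now reveal $x_0$ and put $\Delta=\Phi(\alpha,u)$. It lies in all the ideals. By Lemma
\ref{ZERO} we may assume that $h\nmid\Delta$ in (a) and $\Delta\ne0$ in (b). Its size is
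$O(n^2D)$.
\end{proof}

Auxiliary polynomials vanishing in codimension at least two are a known way to bound
common divisors; see for instance \cite{GP}. What makes them usable here is Lemma
\ref{ZERO}, which allows the degree to be far larger than the number of nodes.

\subsection{Two sieves}

\begin{prop}\label{SIEVEA}
Let $h\nmid g$ be a prime element of moderate size. The probability that some large
$\m$ with $g\notin\m$ contains $h$, $g\ell$ and $g^2q^*$ is negligible.
\end{prop}

\begin{proof}
Call this probability $\pi$. Let $\Omega$ be the set of $\omega$ for which the event
occurs at $x_\omega$, and choose an ideal $\m_\omega$ for it as a function of $x_\omega$.
If $\omega'\ne\omega$, then $x_{\omega'}$ contains a move that does not enter $x_\omega$. By
Lemmas \ref{NONCONST} and \ref{ATOM}, it is negligibly likely that
$g\ell_{\omega'}\in\m_\omega$. As $K$ is moderate, we may assume that the $\m_\omega$ are
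distinct. They all contain $h$ and the $\Delta$ of Lemma \ref{CURVE}(a). Lemma
\ref{BEZOUT} gives
\[
\pi=\E|\Omega|/K\le2n^3K^{-1/2}\sz h+\text{negligible}.
\]
Since $m$ can be any power of $\ln n$, the proposition follows.
\end{proof}

\begin{prop}\label{SIEVEB}
Let $Z=\emptyset$, $\ell=\ell_r$ and $\|a_0\|_1\le n$. The probability that some large
$\m$ with $2g\notin\m$ contains $g\ell$, $g^2q$ and $(g^2q)'$ is negligible.
\end{prop}

\begin{proof}
Define $\Omega$ and the distinct ideals $\m_\omega$ as in the last proof. Put
$\sigma=n^3K^{1/3}$. Lemma \ref{CURVE}(b) gives an element $\Delta$ for the whole cube,
and an element $\Delta_{k,i}$ for each half cube $\omega_k=i$, all of size at most
$\sigma$.

Fix $k,i$ and an $\omega$ with $\omega_k=1-i$, and condition on all moves except
$b_k^{1-i}$. This determines $\Delta_{k,i}$ and its at most $2\sigma$ prime factors. Apply
Proposition \ref{SIEVEA} to the move $b_k^{1-i}$ and to each of these factors that does
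not divide $2g$. After a union bound, we may assume that
\begin{equation}\label{SEPARATE}
\Delta_{k,i}\notin\m_\omega\quad\text{whenever }\omega\in\Omega\text{ and }\omega_k\ne i .
\end{equation}

For a prime factor $h$ of $\Delta$, let $\Omega_h=\{\omega\in\Omega:h\in\m_\omega\}$. These
sets cover $\Omega$. We claim that $|\Omega_h|\le4\sigma\sz h$. If not, choose $k$ so that
$\omega_k$ is not constant on $\Omega_h$, and let $i$ be its more frequent value. More than
$2\sigma\sz h$ maximal ideals contain both $h$ and $\Delta_{k,i}$, so
$h\mid\Delta_{k,i}$ by Lemma \ref{BEZOUT}. A member of $\Omega_h$ with $\omega_k\ne i$ then
contradicts (\ref{SEPARATE}).

Summing over $h$ gives $|\Omega|\le4\sigma^2$. So our probability is at most
$4n^6K^{-1/3}$ plus a negligible term, and we conclude as before.
\end{proof}

We now return to the random graph $G$.

\begin{prop}\label{LARGE}
Except with negligible probability, every large ideal $\m$ has the following
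properties. If $2\notin\m$, then $\m$ is not isotropic. If $3\in\m$, then $\CC_\m=0$. If
$2\in\m$, then $2\CC_\m=0$.
\end{prop}

\begin{proof}
By a union bound over $w$, it suffices to consider witnesses $v$ with $v_w=1$. By
(\ref{TRANSFER}) we may work in $G_x$, where $T$ is fixed and $a=a_0+x$.

Suppose that $\det T\notin\m$, and take $Z=\emptyset$. By Lemma \ref{VANISH}, $q$ and
$\ell_r$ vanish modulo $\m$, and so does $q'$ if $v\cdot v=0$. Proposition \ref{SIEVEB}
gives the first assertion. Proposition \ref{SIEVEA} with $h=3$ gives the second, and with
$h=2$ it gives the third in the mixed case. In the pure case it shows that $\tilde q$ is a
unit at $\m$, so $2\in(q,\ell_r)\OO_\m$. But the relations at $V_0$ show that $\CC_\m$ is
generated by $e_w$, and the relations at $w$ and $\one=0$ then say that $q$ and $\ell_r$
kill $e_w$.

It remains to exclude that $\m$ contains one of the at most $n$ prime factors $h$ of
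$\det T$. These are nonconstant and have size at most $n^2$. For each $h$, choose $Z$ so
that $h\nmid g$ and $|Z|$ is the corank of $T$ modulo $h$. Then $1\le|Z|\le n^{0.55}$. If
$g\notin\m$, Lemma \ref{VANISH} applies, and we use Proposition \ref{SIEVEA} with
$\ell=\ell_u$ for some $u\in Z$. By Lemma \ref{BEZOUT}, only $O(n^4)$ ideals contain both
$g$ and $h$, and they do not depend on $x$. For each large one fix a nonzero $f\in\ker T$
over $k(\m)$; it is not constant, by (\ref{CONST}). The equation $Tv=a$ forces
$(a_0+x)\cdot f=0$, and Lemma \ref{ATOM} applies.
\end{proof}

\section{The small ideals}\label{SMALL}

Small ideals cannot all be excluded. We show instead that they contribute little.

\begin{prop}\label{SMALLP}
With probability $1-o(1/n)$, we have
$\sum_{\m\ \mathrm{small}}\ln|\CC_\m|\le n^{0.3}$.
\end{prop}

This follows from the next two lemmas.

\begin{lemma}
With probability $1-o(1/n)$, at most $n^{0.1}$ small ideals are relevant.
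\end{lemma}

\begin{proof}
Let $\m_1,\dots,\m_{20}$ be distinct small ideals. Suppose that $G$ is good and that all
of them are relevant. For any choice of the second node, the restriction of a witness to
$V_0$ is almost harmonic, and (\ref{CONST}) shows that it is not constant. Combine the
witnesses into one function with values in $H=\bigoplus k(\m_i)$. The submodule $H_0$ of
Proposition \ref{FINITE} has a nonzero image in each factor, so $H_0=H$. The elements with
some zero coordinate form a test set of density at most $1-2^{-20}$. Hence all $20$
witnesses are nonzero at $\eps n$ nodes.

So, at the cost of a factor $1/\eps$, we may fix a node $w$ and require all the witnesses
to be nonzero there. For each $i$ choose $Z$ as in Lemma \ref{VANISH}. That lemma shows
that $q$ and one specified form $\ell$ vanish modulo $\m_i$; we take $\ell_r$ if
$Z=\emptyset$, and some $\ell_u$ otherwise. If $2\in\m_i$, we keep only the condition on
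$\ell$. By (\ref{TRANSFER}) and Lemma \ref{FOURIER}, all the $\m_i$ are relevant with
probability at most $C\prod\psi(\m_i)+\text{tiny}$. Here $\psi(\m)=|k(\m)|^{-1}$ if
$2\in\m$, and $\psi(\m)=|k(\m)|^{-2}$ otherwise.

There are at most $\Theta^2$ small ideals, and the sum of $\psi$ over them is $O(\theta)$.
So the $20$th factorial moment of the number of relevant ones is $O(\theta^{20})$.
Markov's inequality gives the failure probability $n^{-2+o(1)}$.
\end{proof}

\begin{lemma}
Except with negligible probability, $\ln|\CC_\m|\le6\theta^{14}$ for all small $\m$.
\end{lemma}

\begin{proof}
Fix $\m=(p,\varphi)$, and let $j$ be the corank over $k(\m)$ of $L-\lambda$ on
$V\setminus\{r\}$. Suppose that $j>\theta^2$, and choose $w$ in the support of a null
vector. Then $T$ has corank $j-1$, and by Lemma \ref{VANISH} some $\theta^2$ forms
$\ell_u$, specified by $T$, vanish modulo $\m$. By (\ref{TRANSFER}) and Lemma
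\ref{FOURIER}(i), this has probability $O(2^{-\theta^2})$, which survives the union bound
over $w$ and $\m$. If $j=0$, then $\CC_\m=0$.

So we may fix nodes $w_1,\dots,w_j$, with $1\le j\le\theta^2$, such that $L-\lambda$ is
invertible over $\OO_\m$ after deleting them and $r$. Let $y^k$ be the vector that is $1$
at $w_k$, vanishes at the other deleted nodes, and satisfies $Ly^k=\lambda y^k$ elsewhere.
Put
\[
\sigma_{k0}=\one\cdot y^k,\qquad
\sigma_{kl}=\sigma_{lk}=((L-\lambda)y^k)_{w_l}\qquad(1\le k,l\le j).
\]
The module $\CC_\m$ is generated by $e_{w_1},\dots,e_{w_j}$, and the columns of
$(\sigma_{kl})$ are relations. Hence it is killed by all $j\times j$ minors. On the rows
$1,\dots,k$, let $f_k$ be the minor with columns $0,\dots,k-1$, and let $f_k^+$ be the minor
with columns $0,\dots,k-2,k$. Put $f_0=1$.

Write $[f,f^*]=\log_p|\OO_\m/(f,f^*)|$. By Nakayama's lemma, whether this is at most $N$
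depends only on $f,f^*$ modulo $\m^{N+1}$. Put $\kappa=\theta^3$. If $[f,p]=e$ and $[f,f^*]$
are finite, $\alpha\in\OO_\m$, and $z$ is a uniform $p$-adic integer, then
\begin{equation}\label{PERTURB}
\Pr\bigl([f,\alpha+zf^*]>[f,f^*]+\kappa e\bigr)\le e2^{-\kappa}.
\end{equation}
Indeed, the completion of $\OO_\m/(f)$ is a free $\Z_p$-module of rank $e$, and $[f,f^*]$ is
the sum of the valuations of $f^*$ at the $e$ eigenvalues of $\lambda$ on it. At each
eigenvalue, the $z$ for which the valuation of $\alpha+zf^*$ exceeds that of $f^*$ by more
than $\kappa$ lie in one class modulo $p^\kappa$.

Put $e_0=2\theta^6$, and let $\mathcal A_k$ be the event that
\[
[f_k,p]\le2\theta\kappa k\quad\text{and}\quad[f_k,f_k^+]\le3\kappa e_0k,
\]
with $\mathcal A_0$ certain. The first bound is at most $e_0$. We claim that
$\mathcal A_{k-1}\setminus\mathcal A_k$ has probability $O(e_02^{-\kappa})$.

Apply (\ref{TRANSFER}) with $w=w_k$, and let $Z$ consist of the other $w_l$. The move changes
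only row and column $k$, so it does not affect $\mathcal A_{k-1}$. The entries of row $k$ are
$\ell_r$, the $\ell_u$ and $\sigma_{kk}=q$. All our events are determined modulo
$\m^{\theta^{12}}$. Modulo this ideal, Lemma \ref{FOURIER} gives two facts, each with a tiny
error. The $\sigma_{kl}$ with $l\ne k$ are independent and uniform. And the law of the row does
not change if we add twice an independent uniform element to $\sigma_{kk}$.

The coefficient of $\sigma_{k,k-1}$ in $f_k$ is $f_{k-1}$. In the discrete valuation ring
$\OO_\m/(p)$, the order of $f_k$ therefore exceeds that of $f_{k-1}$ by more than $\kappa$ with
probability at most $2^{-\kappa}$. As $\deg\varphi\le2\theta$, this gives the first bound. For
$k\ge2$, the coefficient of $\sigma_{k,k-2}$ in $f_k$ is $-f_{k-1}^+$, so by (\ref{PERTURB}) we
may assume
\[
[f_{k-1},f_k]\le[f_{k-1},f_{k-1}^+]+\kappa e_0 .
\]
For $k=1$ the left side is $0$. The coefficient of $\sigma_{kk}$ in $f_k^+$ is $f_{k-1}$, so by
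(\ref{PERTURB}) again we may assume
\[
[f_k,f_k^+]\le[f_k,2f_{k-1}]+\kappa e_0\le[f_{k-1},f_k]+(\kappa+1)e_0 .
\]
This proves the claim.

There are only $e^{o(\kappa)}$ choices of $\m$, $k$ and the $w_l$, so we may assume that
$\mathcal A_j$ holds. Then $\ln|\CC_\m|\le j[f_j,f_j^+]\ln p\le6\theta^{14}$.
\end{proof}

\section{Reconstructing the graph}\label{END}

\begin{proof}[Proof of Theorem \ref{MAIN}]
With probability $1-o(1)$, $G$ is good and satisfies Propositions \ref{LARGE} and
\ref{SMALLP} for every root. Fix a root $r$. The module $\CC\otimes\Z_3$ is the sum of its
completions at the maximal ideals containing $3$. These vanish for large ideals and are finite
for small ones. Hence the finitely generated group $\CC$ is finite.

Let $(G',r')$ sound like $(G,r)$, and take $Q$ and $B$ from Lemma \ref{LATTICE}. By
Proposition \ref{LARGE}, the module $2B$ has no component at a large ideal. So
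$\ln|2B|\le n^{0.3}$. Put $H=\Hom(2B,\Q/\Z)$, and let $v_i\in H$ be the $i$th coordinate
function. Then $Lv=\lambda v$, so $v$ is almost harmonic after deleting any two nodes.

Let $z$ be a column of $Q$. Evaluation at $2z$ is a character $\chi$ of $H$ with
$\chi(v_i)=2z_i\bmod1$. Since $z$ is a unit vector, the sum in (\ref{SPREAD}) is $O(n)$.
Therefore $2z_i\bmod 1$ is constant outside any two nodes, and hence everywhere. As $e_r$ is a
column of $Q$, we have $z_r\in\{0,1\}$. So $2Q$ is an integer matrix.

The last step is a simple case of the arguments for bounded denominators in \cite{WZ,X}. Each
column has sum $1$, so it is either some $e_i$ or has four entries $\pm\frac12$. Let $S$ be the
union of the supports of the columns of the second kind. There are $|S|$ such columns, and each
node of $S$ lies in four supports. For all columns $z,z^*$, the number $z\cdot Lz^*$ is an entry
of $L'$, and so an integer.

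If $|S|\ge n/4$, we can choose $n/52$ disjoint supports. Any two of them are joined by an even
number of edges, contrary to Lemma \ref{BASIC}(d). If $0<|S|<n/4$, take one support. For
$i\notin S$ the vector $e_i$ is a column, so $i$ has an even number of neighbors in this support.
This holds for more than $3n/4$ nodes, contrary to Lemma \ref{BASIC}(c). Thus $S=\emptyset$, and
$Q$ is a permutation matrix. It gives an isomorphism from $(G',r')$ to $(G,r)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ALL} and \ref{REG}]
In $G(n,1/2)$ the degrees are concentrated, and their parities are uniform subject to an even
sum. So the degree sequence is admissible with probability $1-o(1)$, and Theorem \ref{ALL}
follows by conditioning on it.

By (\ref{MWF}), at least a fraction $e^{-O(n\ln n)}$ of all graphs are regular. By Chernoff's
bound for the number of edges, at most a fraction $e^{-cn\ln^2n}$ are regular with an
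inadmissible degree. So almost every regular graph is audible. Finally, the simple random walk
on a $d$-regular graph returns at time $2$ with probability $1/d$. Its return time distribution
therefore determines $d$, hence all the numbers $e_r\cdot A^ke_r$, and hence $p_t$.
\end{proof}

\section{Concluding remarks}\label{CONCL}

1. The last problem in \cite{BKLRT} asks what can be learned by watching the interchange process
at one node, and whether this is more than can be learned from one particle. Theorem \ref{ALL}
answers it for almost all graphs: everything can be learned, and one particle is enough.

\medskip

2. Our proof uses the root in an essential way, to make $Q$ rational. It says nothing about
Haemers' conjecture that almost every graph is determined by its spectrum alone.

\medskip

3. We close with two questions that remain open.

\medskip

\noindent{\bf Problem:} Does Theorem \ref{ALL} hold for the discrete time simple random walk? On
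an irregular graph its transition matrix is not integral at the primes dividing the degrees, and
our argument gives no control of $Q$ at these primes.

\medskip

\noindent{\bf Problem:} How long must the spelunker listen? We use the exact return
probabilities, and we give neither a useful bound on the observation time nor an efficient way of
computing the graph from them.

\end{document}
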